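# Eremenko's conjecture fails in the Speiser class and for functions of finite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an entire function with exactly two singular values whose escaping set has single-point components. For every $\rho>1$ we also construct an entire function of order $\rho$ whose escaping set has a bounded component. This answers both parts of a question of Martí-Pete, Rempe and Waterman.

## 1. Introduction

Let $f$ be a transcendental entire function, with Julia set $J(f)$ and escaping set $I(f)=\{z:f^n(z)\to\infty\}$. The Eremenko–Lyubich class $\mathcal B$ consists of those $f$ whose set of singular values is bounded. The Speiser class $\mathcal S$ consists of those for which it is finite.

Eremenko [E] conjectured in 1989 that every component of $I(f)$ is unbounded. The main known results are these.

* The conjecture holds if $f\in\mathcal B$ **and** $f$ has finite order (Rottenfußer, Rückert, Rempe and Schleicher [RRRS]; see also Barański [Ba]).
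* It holds if the postsingular set is bounded (Rempe [R1]).
* Two stronger statements fail in $\mathcal B$ and in $\mathcal S$: that escaping points can be joined to $\infty$ by escaping curves [RRRS, Bi], and that they can be joined to $\infty$ by uniformly escaping connected sets [R3].
* The conjecture is false in general (Martí-Pete, Rempe and Waterman [MRW]). Their examples have infinite order and lie outside $\mathcal B$.

The authors of [MRW] ask, under "Further questions" in their §1: *Can $I(f)$ have a bounded connected component if $f\in\mathcal B$ has infinite order, or if $f\notin\mathcal B$ has finite order?* We show that both can happen.

**Theorem A.** *There is a transcendental entire function $f$ with exactly two singular values, and a proper embedding $\Gamma:\mathbb R\to\mathbb C$, such that:*

1. *$\Gamma(\mathbb R)$ is a component of $J(f)$;*
2. *$\Gamma(t)\in I(f)$ for almost every $t$, and $\Gamma(t)\notin I(f)$ for every rational $t$;*
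3. *every escaping point of $\Gamma(\mathbb R)$ is a component of $I(f)$.*

*The single-point components of $I(f)$ are dense in $J(f)$.*

**Theorem B.** *For every $\rho\in(1,\infty)$ there is an entire function of order $\rho$ whose escaping set has a bounded component.*

Thus neither hypothesis in the theorem of [RRRS] can be omitted. The number two in Theorem A is optimal, since a function with one singular value has the form $ae^{bz}+c$ and satisfies the conjecture.

Rempe's rigidity theorem implies that the uniform version of Eremenko's property is constant on each quasiconformal equivalence class in $\mathcal B$ [R2, Appendix A]. Theorem A shows that Eremenko's property itself is not: by [R1], it holds for $\varepsilon f$ when $\varepsilon\ne0$ is small.

**Sources of the ideas.** From [MRW] we take the strategy of isolating a curve by an attracting basin and cutting it with non-escaping points. Hooked tracts come from [RRRS, R3]. From [R2] we take the principle that a quasiconformal change of coordinates causes only bounded errors along backward orbits near infinity. We also use Bishop's folding theorem [Bi].

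The new mechanism for Theorem A is to pull back a U-shaped strip along an escaping critical orbit and then open it out through a critical point. For Theorem B, we approximate at widely separated scales, with all uncontrolled growth confined to a region where $e^z$ dominates it.

The two proofs are independent and have separate notation.

## 2. Proof of Theorem A

Write $\mathbb H=\{\operatorname{Re}w>0\}$. Constants, including those in $O(\cdot)$ and $\asymp$, are independent of the indices $j,k$ and of the point considered.

### 2.1. A real model

Let $\Lambda:\mathbb R\to\mathbb R$ be the odd function with
$$\Lambda(x)=\tfrac1\pi\log\bigl(1+\log(1+\log(1+x))\bigr)\qquad(x\ge0).$$
It is an increasing homeomorphism with Lipschitz constant $1/\pi$. We write $\Lambda^k$ for its iterates.

Let $(r_k)_{k\ge1}$ list every rational number infinitely often. Starting from $\xi_1(t)=t$, define homeomorphisms $\xi_k$ of $\mathbb R$ recursively. Choose a nonzero integer $c_k$ with $|c_k-\xi_k(r_k)|\le1$, and define $\xi_{k+1}$ by
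$$\xi_k=c_k+\Lambda^{k+2}\circ\xi_{k+1}.\tag{1}$$
The set $\{t:|\xi_k(t)-c_k|\le k\}$ has length at most $2k\pi^{1-k}$. By the Borel–Cantelli lemma and the choice of $c_k$,
$$|\xi_k(t)-c_k|\to\infty\quad\text{for almost every }t,\text{ but for no rational }t.\tag{2}$$

### 2.2. A tree

Identify $\mathbb C$ with $\mathbb R^2$. Put $E_0=(0,\infty)\times(0,1)$ and $Q_0=\overline{E_0}$. For $k\ge1$ put
$$Q_k=[0,\infty)\times[4k,4k+3],\quad E_k=(1,\infty)\times(4k+1,4k+2),\quad U_k=\operatorname{int}Q_k\setminus\overline{E_k}.$$
Thus $U_k$ is a U-shaped strip around $E_k$, with two infinite arms.

Define a signed position $P$ on $U_k$ as follows. Set $P=0$ where $\operatorname{Re}z\le1$. Elsewhere, set $P=\operatorname{Re}z-1$ on the upper arm and $P=1-\operatorname{Re}z$ on the lower arm. The vertical segment $\{P=c_k\}$ is the *wall* of $U_k$. It divides $U_k$ into
$$U_k^-=\{P<c_k\},\qquad U_k^+=\{P>c_k\}.$$

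Let $T$ be the union of:

* the imaginary axis;
* the rays $[0,\infty)+in$, for all integers $n$ not of the form $4k+1$ or $4k+2$ with $k\ge1$;
* the curves $\partial E_k$ and the walls, for $k\ge1$.

Then $T$ is a tree in the square grid. One of its faces is the left half-plane. We call the other faces *corridors*. Each is a half-strip of width one, either straight or with one U-turn.

Define the *depth* $d$ by $d=|P-c_k|$ on $U_k^\pm$, and as the distance from the closed end on the other corridors. Both $P$ and $d$ are 1-Lipschitz along curves. Put
$$S=\{w:|w|\ge1,\ |\arg w|\le\pi/3\}.$$

**Lemma 1.** *Each corridor $\Omega$ has a conformal map $\tau_0:\Omega\to\mathbb H$ such that, uniformly in $\Omega$:*

*(a) $1+|\tau_0|\asymp e^{\pi d}$;*

*(b) $\tau_0^{-1}(S)$ has distance at least some $\varepsilon_0>0$ from $\partial\Omega$;*

*(c) for each $\delta\in(0,1)$, the images of boundary segments of length $\delta$ have length bounded below.*

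*Proof.* On $\Omega_0=(0,\infty)\times(-\frac12,\frac12)$ use $\sinh\pi z$. This handles the straight corridors.

For a bent corridor, take a uniformly bi-Lipschitz map $h:\Omega_0\to\Omega$, for the path metrics, that is an orientation-preserving isometry on each side of one unit square. Normalise $\tau_0$ so that $q=\tau_0\circ h\circ(\sinh\pi\,\cdot)^{-1}$ fixes $0$ and $\infty$, and extend $q$ by reflection.

Then $q$ is uniformly quasiconformal, and conformal outside a round annulus about $0$ of bounded modulus. By quasisymmetry we can rescale $\tau_0$ so that $|q(w)|\asymp|w|$ on this annulus. The maximum principle for $q(w)/w$ and its reciprocal extends this estimate to the whole plane. This gives (a).

By quasisymmetry, $q^{-1}(S)\subset\{|w|\ge c,\ \operatorname{Re}w\ge c|w|\}$ for some $c>0$, which gives (b). A boundary arc of $\Omega_0$ of length comparable to $\delta$ has a $\sinh$-image $I$ with $|I|\ge c(\delta)(1+\max_I|w|)$. Quasisymmetry now gives (c). ∎

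### 2.3. Folding

A tree has *bounded geometry* if its edges are uniformly $C^2$, adjacent edges have comparable lengths and meet at angles bounded below, and $\operatorname{diam}e/\operatorname{dist}(e,e')$ is bounded for non-adjacent edges. Put $T(r)=\bigcup_e\{z:\operatorname{dist}(z,e)<r\operatorname{diam}e\}$.

**Folding theorem** ([Bi, Theorem 1.1 and its proof]; see also [BL, Theorem 3.1]). *Let $T$ be an unbounded, locally finite tree of bounded geometry. Let $\tau$ map each face conformally onto $\mathbb H$, with $\infty\mapsto\infty$, so that each side of each edge has an image of length at least $2\pi$. There are $K$ and $r$, depending only on the bounded geometry constants, with the following properties.*

* *There is a tree $T'\subset T(r)$, obtained from $T$ by adding vertices and attaching finite trees. Each face $\Omega$ of $T$ contains exactly one face $\Omega'$ of $T'$.*
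* *There are $K$-quasiconformal homeomorphisms $\eta:\Omega'\to\mathbb H$, equal to $\tau$ off $T(r)$, that take sides of edges to segments between consecutive points of $\pi i\mathbb Z$.*
* *For some $K$-quasiconformal $\varphi:\mathbb C\to\mathbb C$, the map $\cosh\circ\eta\circ\varphi^{-1}$ extends to an entire function with critical values $\pm1$ and no finite asymptotic values.*

Divide our tree into edges of length $\delta$, where $1/\delta\ge3$ is an integer. The bounded geometry constants do not depend on $\delta$. We may therefore fix $\delta$ so that
$$\varepsilon:=r\delta<\min\bigl(\varepsilon_0,1/(10K)\bigr).$$
Take $\tau=A\tau_0$ on the corridors and $\tau(z)=-Az$ on the left half-plane. By Lemma 1(c), the theorem applies for a sufficiently large $A\ge1$. Set
$$g=\pi i\,(1+\cosh\circ\eta\circ\varphi^{-1}).$$
The singular values of $g$ are $0$ and $2\pi i$, and $g^{-1}([0,2\pi i])=\varphi(T')$. By Lemma 1, in every corridor
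$$\eta^{-1}(w)=\tau^{-1}(w),\qquad d(\tau^{-1}(w))=\tfrac1\pi\log|w|+O(1)\qquad(w\in AS).\tag{3}$$

A tilde denotes the image of a set under $\varphi$. On these images, $P$ and $d$ mean $P\circ\varphi^{-1}$ and $d\circ\varphi^{-1}$. We also put $X=\operatorname{Re}\varphi^{-1}$.

Let $o=-1-\pi i/(2A)$, and normalise $\varphi(o)=0$. The curve $\gamma=\varphi(o+(-\infty,0])$ joins $0$ to $\infty$. On it, $g=\pi i-\pi\sinh s$ with $s\ge A$, so
$$\operatorname{Re}g<-1\quad\text{on }\gamma.\tag{4}$$

Fix a branch $\operatorname{Log}$ of the logarithm on $D=\mathbb C\setminus\gamma$. Near infinity, a quasiconformal map satisfies $\log|\varphi(z)|\asymp\log|z|$ and $\arg\varphi(z)-\arg z=O(\log|z|)$; see [EL, Lemma 4] or [R2, §2]. Also, $\varphi$ is conformal near $o$. Hence, for some $B\ge1$,
$$|\operatorname{Im}\operatorname{Log}z|\le B(1+|\operatorname{Re}\operatorname{Log}z|)\qquad(z\in D),\tag{5}$$
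$$1+|\operatorname{Log}z|\asymp\log(2+X(z)+j)\qquad(z\in\tilde Q_j).\tag{6}$$

### 2.4. Passing through a wall

Put $G=\mathbb C\setminus i[2\pi,\infty)$ and $G'=\mathbb C\setminus i[0,\infty)$.

**Lemma 2.** *For each $k\ge1$ there are a component $V_k\subset\tilde U_k$ of $g^{-1}(G)$ and inverse branches $s_k^\pm:G'\to V_k\cap\tilde U_k^\pm$ of $g$ such that:*

*(a) continuing $s_k^-$ once clockwise around $0$ in $G$ gives $s_k^+$;*

*(b) $d(s_k^\pm(\omega))=\frac1\pi\log\log|\omega|+O(1)$ for $|\omega|\ge R_1$, where $R_1\ge3$ is a constant;*

*(c) for every compact $\mathcal K\subset G$, the function $|P-c_k|$ is bounded on $V_k\cap g^{-1}(\mathcal K)$, uniformly in $k$.*

*Proof.* We first show that the $\eta$-images of the edges of $T'$ lying in walls are uniformly bounded. Let $i[t-\frac\pi2,t+\frac\pi2]$ be such an image, seen from $\Omega=U_k^\pm$, and suppose that $|t|$ is large. Consider the curves
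$$u\mapsto it+\tfrac\pi2\sinh(u+i\vartheta),\qquad 0<u\le u_0:=\log(100|t|),$$
for $|\vartheta|<\pi/4$. This family has modulus $\pi/(2u_0)$. Its curves lie in $\mathbb H\cap\{|w|\ge|t|/2\}$ and end in $AS$.

By Lemma 1(a), we have $|\tau|<|t|/2$ on $\{d\le\ell\}$, where $\ell=\frac1\pi\log|t|-O(1)$. So the $\eta$-preimage of each curve starts on the wall, ends at depth greater than $\ell$, and lies in $T(r)$ wherever $d\le\ell$. For large $\ell$, the set $\Omega\cap T(r)\cap\{d\le\ell\}$ has area at most $3\varepsilon\ell$. The preimage family therefore has modulus at most $3\varepsilon/\ell$, and
$$\frac{\pi\ell}{2u_0}\le3K\varepsilon<\frac3{10}.$$
The left side tends to $1/2$ as $|t|\to\infty$. Hence $t$ is bounded.

Now choose a vertex $a$ in the interior of the wall with $g(\varphi(a))=0$. Let $V_k$ be the component of $g^{-1}(G)$ containing $\varphi(a)$. The only singular value in $G$ is $0$. Hence $g:V_k\to G$ is conformally equivalent to $z^\nu$ on the unit disc, where $\nu$ is the valence of $a$ in $T'$.

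The $\nu$ inverse branches $G'\to V_k$ correspond to the $\nu$ corners of $T'$ at $a$. Each maps into $\tilde U_k^-$ or $\tilde U_k^+$, and both cases occur. Their images are dense in the open set $V_k$, so $V_k\subset\tilde U_k$. Clockwise continuation permutes the branches cyclically, so some consecutive pair satisfies (a).

Along the boundary of either face, all corners at $a$ occur between the two wall edges at $a$. By the first part, they correspond under $\eta$ to distinct points of a fixed finite subset of $\pi i\mathbb Z$. Thus $\nu$ is bounded. Moreover, $\eta\circ\varphi^{-1}\circ s_k^\pm$ belongs to a fixed finite set of inverse branches of $\pi i(1+\cosh)$. Each of these equals $\log|\omega|+O(1)$ near infinity, so (3) gives (b).

Since $\nu$ is bounded, $V_k\cap g^{-1}(\mathcal K)$ lies within bounded hyperbolic distance of $\varphi(a)$ in $V_k$. By quasiconformality, the corresponding statement holds in $\varphi^{-1}(V_k)$. This simply connected domain lies in $U_k$, so its hyperbolic density is bounded below. This proves (c). ∎

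### 2.5. The function $f$

Let
$$Z=\{\omega:|\operatorname{Im}\omega|\le1+B|\operatorname{Re}\omega|\}\subset G.$$
Fix an $\mathbb H$-valued inverse branch $w$ of $\pi i(1+\cosh)$ on $\{|\omega|>2\pi\}\setminus i(-\infty,0]$. For a large integer $N$, it is defined on $Z+2\pi iN$ and maps this set into $AS$. For $j\ge0$ define
$$\sigma_j:Z\to\tilde E_j,\qquad \sigma_j(\omega)=\varphi\circ(\tau|_{E_j})^{-1}\bigl(w(\omega+2\pi iN)\bigr).$$
By (3),
$$g(\sigma_j(\omega))=\omega+2\pi iN,\qquad X(\sigma_j(\omega))=\tfrac1\pi\log\log(3+|\omega|)+O(1).\tag{7}$$

Put $\Delta_j=\sigma_j(Z\cap\{|\omega|\le j+1\})$. These sets are compact, and $\Delta_0$ is a closed topological disc. By (6) and (7), $|\operatorname{Log}z|=O(j+1)$ on $\Delta_j$.

For $\lambda\in\Delta_0$ and a positive integer $M$, set
$$f_\lambda=\lambda e^{Mg},\qquad L_\lambda(z)=\frac{\operatorname{Log}z-\operatorname{Log}\lambda}{M}.$$
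Using (4) and (5), fix $M$ so large that for all $\lambda\in\Delta_0$:

* $L_\lambda(D)\subset Z$, and $|L_\lambda|\le j+1$ on $\Delta_{j+1}$ for every $j\ge0$;
* $f_\lambda(\gamma\cup D_0)\subset\frac12D_0$, where $D_0$ is a disc about $0$ on which $\operatorname{Re}g<-1$.

Then $\gamma$ lies in an attracting basin. The maps
$$e_j=\sigma_j\circ L_\lambda:D\to\tilde E_j$$
are inverse branches of $f_\lambda$, and $e_j(\Delta_{j+1})\subset\Delta_j$.

Pick $u_n\in\Delta_n$. By Brouwer's theorem, the continuous self-map $\lambda\mapsto e_0\circ\dots\circ e_{n-1}(u_n)$ of $\Delta_0$ has a fixed point. Letting $n\to\infty$ along a diagonal subsequence, we obtain $\lambda\in\Delta_0$ and points $v_j\in\Delta_j$ with
$$v_0=\lambda,\qquad v_j=e_j(v_{j+1}).$$

Fix this $\lambda$, and write $f=f_\lambda$ and $L=L_\lambda$. The singular values of $f$ are exactly the omitted value $0$ and the critical value $\lambda$. The orbit of $\lambda$ is $(v_j)$.

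### 2.6. Inverse branches that follow the model

By (6),
$$\tfrac1\pi\log\log(3+|L(z)|)=\Lambda(X(z))+O(j+1)\qquad(z\in\tilde Q_j).\tag{8}$$
Hence $X(e_j(z))=\Lambda(X(z))+O(j+1)$ on $\tilde Q_{j+1}$. Put
$$\theta_k=e_0\circ\dots\circ e_k:D\to\tilde E_0.$$
Since $\Lambda$ is $1/\pi$-Lipschitz and $\sum(j+1)\pi^{-j}<\infty$,
$$X(\theta_k(z))=\Lambda^{k+1}(X(z))+O(1)\qquad(z\in\tilde Q_{k+1}).\tag{9}$$

**Lemma 3.** *There are a constant $C_0>0$ and holomorphic maps $\Psi_k:\tilde U_{k+1}\to V_k$, for $k\ge1$, such that $g\circ\Psi_k=L\circ\theta_k$ and*
$$\bigl|P(\Psi_k(z))-c_k-\Lambda^{k+2}(P(z))\bigr|\le C_0.\tag{10}$$
*In particular, $f\circ\Psi_k=\theta_k$ and $f^{k+2}\circ\Psi_k=\mathrm{id}$.*

*Proof.* The map $h_k=L\circ\theta_k:D\to G$ is univalent and vanishes at $v_{k+1}\in\tilde E_{k+1}$. Define $\rho_k$ by $\Lambda^{k+1}(\rho_k)=C_1$, where $C_1>1$ is a constant. By (9), we can choose $C_1$ so large that
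$$\operatorname{Re}h_k>R_1\quad\text{on }F_k:=\tilde Q_{k+1}\cap\{X>\rho_k\}.$$
In particular $v_{k+1}\notin F_k$. The set $F_k\cap\tilde U_{k+1}$ has an upper component $F_k^+$ and a lower component $F_k^-$.

The simply connected domain $\tilde U_{k+1}$ omits $v_{k+1}$. So $h_k$ has a lift $\Psi_k:\tilde U_{k+1}\to V_k$ under $g$ that equals $s_k^+\circ h_k$ on $F_k^+$.

Consider a simple loop that runs from $F_k^-$ to $F_k^+$ inside $\tilde U_{k+1}$ and returns inside $F_k$. It winds once clockwise around $v_{k+1}$. Its image under $h_k$ therefore winds once clockwise around $0$, and the returning part of the image lies in $\mathbb H\subset G'$. By Lemma 2(a), $\Psi_k=s_k^-\circ h_k$ on $F_k^-$.

For $z\in F_k^\pm$, Lemma 2(b), (8) and (9) give
$$P(\Psi_k(z))-c_k=\pm\Lambda(X(\theta_k(z)))+O(1)=\Lambda^{k+2}(P(z))+O(1).$$
If instead $X(z)\le\rho_k$, then by (9) the point $h_k(z)$ lies in a fixed compact subset of $G$. Thus $P(\Psi_k(z))-c_k$ is bounded, by Lemma 2(c). Since $|\Lambda^{k+2}(P(z))|\le\Lambda(C_1)$, the estimate (10) holds in this case too. ∎

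### 2.7. The curve $\Gamma$

For $t\in\mathbb R$ put
$$W_k(t)=\{z\in\tilde U_k:|P(z)-\xi_k(t)|\le2C_0\}.$$
By (1) and (10),
$$\Psi_k(W_{k+1}(t))\subset W_k(t).\tag{11}$$

**Lemma 4.** *The hyperbolic diameter of $\Psi_{k-1}(W_k(t))$ in $\tilde U_{k-1}$ tends to zero as $k\to\infty$, uniformly in $t$.*

*Proof.* The map $h_{k-1}$ sends $D\setminus\{v_k\}$ into $G\setminus\{0\}$. Hence $\Psi_{k-1}$ continues to a holomorphic map from the universal cover of $D\setminus\{v_k\}$ into $\tilde U_{k-1}$.

The set $Q_k$ has distance at least $4k$ from $\varphi^{-1}(\gamma)$. By Lemma 1(b), $U_k$ has distance at least $\varepsilon_0$ from $v=\varphi^{-1}(v_k)$. It follows that the hyperbolic density of $\varphi^{-1}(D\setminus\{v_k\})$ tends to zero uniformly on $U_k$. Indeed, if $|z-v|\ge\sqrt k$, compare with the disc of radius $\sqrt k$ about $z$. Otherwise compare with the punctured disc of radius $4k$ about $v$.

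Any two points of $\varphi^{-1}(W_k(t))$ are joined in $U_k$ by a path of bounded Euclidean length. The hyperbolic length of this path therefore tends to zero. The lifts of $\varphi$ to the universal covers are $K$-quasiconformal, and so are uniformly equicontinuous in the hyperbolic metrics. The Schwarz–Pick lemma completes the proof. ∎

Fix $j$. The sets $\Psi_j\circ\dots\circ\Psi_{k-1}(W_k(t))$ are nonempty and nested, and their hyperbolic diameters in $\tilde U_j$ tend to zero. They converge to a point $b_j(t)\in W_j(t)$, and
$$b_j(t)=\Psi_j(b_{j+1}(t)).$$
Define $\Gamma(t)=b_1(t)$.

The map $\Gamma$ is continuous by Lemma 4, because $W_k(t')$ meets $W_k(t)$ when $t'$ is close to $t$. If $\Gamma(t)=\Gamma(t')$, then $|\xi_k(t)-\xi_k(t')|\le4C_0$ for all $k$, so $t=t'$. Finally, $|P(\Gamma(t))-t|\le2C_0$. Thus $\Gamma$ is a proper embedding.

Put $\Theta_k=\Psi_1\circ\dots\circ\Psi_{k-1}$. This is an inverse branch of an iterate $f^{n_k}$ on $\tilde U_k$. We claim that
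$$\Gamma(\mathbb R)=\bigcap_k\Theta_k(\tilde U_k).\tag{12}$$
One inclusion is clear. For the other, suppose that $z=\Theta_k(z_k)$ for every $k$. By (11), the nonempty compact intervals $\{t:z_k\in W_k(t)\}$ are nested. For $t$ in their intersection, $z=\Gamma(t)$.

### 2.8. Conclusion

**Which points escape.** Put $y_k=f(b_k(t))=\theta_k(b_{k+1}(t))\in\tilde E_0$. By (9) and (1),
$$X(y_k)=\Lambda^{-1}\bigl(|\xi_k(t)-c_k|\bigr)+O(1).$$
Thus $y_k\to\infty$ if and only if $|\xi_k(t)-c_k|\to\infty$.

Suppose that $y_k\to\infty$. The orbit of $\Gamma(t)$ consists of the points $b_k(t)\in\tilde Q_k$ and the points $f^j(y_k)\in\tilde E_j$ for $0\le j\le k$. For fixed $j\ge1$ we have $y_k=\theta_{j-1}(f^j(y_k))$, so (9) shows that $f^j(y_k)\to\infty$ as $k\to\infty$. A bounded set meets only finitely many $\tilde Q_j$. Hence the whole orbit tends to infinity. Together with (2), this proves assertion 2.

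**Isolation of the curve.** Let $Y\subset J(f)$ be connected and contain a point $\Gamma(t)$. Its forward images avoid $\gamma$. So $g(f^{n_k}(Y))$ is a connected subset of $\{\omega:\lambda e^{M\omega}\in D\}$. It contains the point $g(b_k(t))$ of $L(D)$, and $L(D)$ is a component of that set. Therefore $g(f^{n_k}(Y))\subset L(D)\subset G$, and
$$f^{n_k}(Y)\subset V_k\subset\tilde U_k.$$
The image $\Theta_k(\tilde U_k)$ of an inverse branch is a component of $f^{-n_k}(\tilde U_k)$, so it contains $Y$. By (12), $Y\subset\Gamma(\mathbb R)$.

Since $f\in\mathcal B$, we have $I(f)\subset J(f)$ by [EL]. Escaping points are dense in $\Gamma(\mathbb R)$, so $\Gamma(\mathbb R)\subset J(f)$. This proves assertion 1. A connected subset of $I(f)$ that meets the curve lies in $\Gamma(\mathbb R\setminus\mathbb Q)$, and so is a point. This proves assertion 3.

Finally, every iterated preimage of a single-point component of $I(f)$ is again such a component. The backward orbit of every point, with at most one exception, accumulates on all of $J(f)$. Theorem A follows. ∎

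## 3. Proof of Theorem B

Write $x=\operatorname{Re}z$ and $x^+=\max(x,0)$. Fix $\rho>1$, and choose $\beta\in(0,\pi/12)$ with $3\beta<\frac\pi2-\frac\pi{2\rho}$. Put
$$s=\cot\beta,\qquad u=e^{-i(\pi/2+\beta)},\qquad Y(z)=\operatorname{Im}z+s\min(x,0).$$
The *height* $Y$ is positively homogeneous and $(1+s)$-Lipschitz, and $Y(z+iy)=Y(z)+y$ for real $y$. The set $\{Y\ge0\}$ is the sector $0\le\arg z\le\frac\pi2+\beta$.

Fix $\kappa>0$ with $6\kappa(1+s)\le1$ and $4\kappa<\sin(\beta/2)$.

### 3.1. A base function

**Lemma 5.** *There are an entire function $f_0$ of order $\rho$, a truncated sector*
$$\Sigma=\{z:|z|\ge r,\ |\arg(z/u)|\le\beta/2\},$$
*a point $b$ with $\{|z-b|\le2\}\subset\Sigma$, and a constant $C_0$, such that*
$$|f_0-b|\le1\ \text{ on }\Sigma,\qquad |f_0(z)-2z-e^z|\le C_0+\kappa e^x\ \text{ on }\{Y\ge0\}.$$

*Proof.* The Mittag-Leffler function $\mathcal M(z)=\sum_n z^n/\Gamma(1+n/\rho)$ has order $\rho$. It is $O(1/|z|)$ on $\alpha\le|\arg z|\le\pi$ for each $\alpha>\pi/(2\rho)$; see [EMOT, §18.1]. Thus
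$$m(z):=\mathcal M(-z)^3=O\bigl((1+|z|)^{-3}\bigr)\qquad(|\arg z|\le\tfrac\pi2+3\beta).$$

Consider $J(a)=\int_{-i\infty}^{i\infty}m(t)e^{at}\,dt$. Closing the contour to the right shows that $J(a)=0$ for $a\le0$. Rotating it to the rays $\arg t=\pm(\frac\pi2+\beta)$ shows that $J$ is real-analytic for $a>0$. By uniqueness of Fourier transforms, $J$ is not identically zero. So $J(a)\ne0$ for some $a\in(0,\frac12)$. Put
$$\Phi(z)=\frac1{J(a)}\int_{-i\infty}^z m(t)e^{at}\,dt.$$
This entire function has order $\rho$.

Integrating radially to infinity gives $\Phi(z)=O(|z|^{-2})$ for $|\arg(z/u)|\le\beta/2$. On $\{Y\ge0\}$ we have
$$\Phi(z)-1=O\bigl((1+|z|)^{-2}e^{x^+/2}\bigr),$$
by integrating radially when $x\le0$ and vertically upwards when $x>0$. Take $r$ large, $b=2ru$, and $f_0(z)=e^z+b+(2z-b)\Phi(z)$. ∎

### 3.2. Approximation at a large scale

**Lemma 6.** *Let $F$ and $K$ be disjoint closed subsets of $\{\operatorname{Re}\zeta\le1\}$. Suppose that $K$ is compact, $0\in\operatorname{int}F$, and $\mathbb C\setminus(F\cup K)$ is connected. Let $q$ be holomorphic near $K$. For every sufficiently large $R$ there is an entire function $p$ with*
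$$|p(z)-q(z/R)|\le R^{-2}\ \text{ on }RK,\qquad |p|\le R^{-2}\ \text{ on }RF,$$
$$|p(z)|\le R^{-2}e^{x}\ \text{ for }x\ge R,\qquad |p(z)|\le R^{-2}e^{|z|}\ \text{ on }\mathbb C.$$

*Proof.* The Möbius map $w(\zeta)=1/(2-\zeta)$ takes $F\cup K\cup\{\infty\}$ to a compact subset of the closed unit disc with connected complement. We use Runge's theorem with geometric rate of convergence [W, Chapter IV]. It gives $\vartheta<1$ and polynomials $P_N$ of degree at most $N$ such that $P_N\circ w$ is within $O(\vartheta^N)$ of $q$ on $K$ and of $0$ on $F$.

The $P_N$ are uniformly bounded on a disc. By Bernstein's inequality, $|P_N(w)|\le(C(1+|w|))^N$ on $\mathbb C$. In particular, $|P_N'|\le(C')^N$ on $\{|w|\le2\}$.

The entire function $w_T(\zeta)=\int_0^Te^{t(\zeta-2)}\,dt$ satisfies
$$|w_T-w|\le e^{-T}\ \text{ for }\operatorname{Re}\zeta\le1,\qquad |w_T(\zeta)|\le Te^{T(\operatorname{Re}\zeta)^+}\ \text{ on }\mathbb C.$$
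Take $N=\lfloor R^{1/4}\rfloor$, $T=R^{1/2}$ and $p(z)=P_N(w_T(z/R))$. The error on $R(F\cup K)$ is $O(\vartheta^N+(C')^Ne^{-T})$. This gives the first two estimates.

For large $R$ we also have
$$\log|p(z)|\le R^{1/2}+R^{-1/4}x^+\qquad(z\in\mathbb C).$$
This gives the third estimate, and the fourth for $|z|\ge cR$, where $c>0$ is chosen with $\{|\zeta|\le c\}\subset F$. For $|z|\le cR$, the fourth follows from the second. ∎

### 3.3. The construction

Put
$$C_1=C_0+1,\qquad C_2=C_1+2,\qquad W=(1+s)(C_2+1)+4\pi.$$
Fix an integer $j_0$ such that $2^{j_0}\ge10W$ and
$$\tfrac12e^x>C_2+100(1+s)x\qquad(x\ge2^{j_0}).\tag{13}$$
For $k\ge1$ let $t_k=1+10^{-k}$ and $\delta_k=10^{-k-2}$. The intervals
$$I(k,j)=2^j\,[t_k-5\delta_k,\ t_k+5\delta_k]$$
are pairwise disjoint.

We shall choose integers $m_k>j_0$ recursively. List the pairs $(k,j)$ with $j_0\le j\le m_k$ in lexicographic order, and label them by the times $n=0,1,2,\dots$. Let $n_k$ be the time of $(k,m_k)$, and put $R_k=2^{m_k}$. At the time $n$ of $(k,j)$, set
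$$H_n=t_k2^j,\qquad \ell_n=2^{n+j_0+1},\qquad \alpha_n(z)=2z+i(H_{n+1}-2H_n).$$
The heights $H_n$ double during each stage $k$, and drop below $2^{j_0+1}$ at time $n_k+1$. We always have $H_n\le\ell_n$ and $H_{n+1}\le2H_n$.

The ratio $L_k=\ell_{n_k}/R_k$ depends only on $m_1,\dots,m_{k-1}$. Hence the following sets are known **before $m_k$ is chosen**:
$$\Pi_k(c)=\{\zeta:\operatorname{Re}\zeta\ge-(2+c\delta_k)L_k,\ |Y(\zeta)-t_k|\le c\delta_k\}.$$
Let $K_k^1$, $K_k^2$ and $F_k$ be the intersections of $\{\operatorname{Re}\zeta\le1\}$ with, respectively,
$$\Pi_k(1),\qquad \Pi_k(3)\setminus\operatorname{int}\Pi_k(2),\qquad \mathbb C\setminus\operatorname{int}\Pi_k(4).$$
The complement of their union consists of the half-plane $\{\operatorname{Re}\zeta>1\}$ and two channels opening into it. It is therefore connected.

Apply Lemma 6 twice, with $K=K_k^1\cup K_k^2$, $F=F_k$ and $R=R_k$. The first target is $-2it_k$ on $K_k^1$ and $u-2\zeta$ on $K_k^2$. The second is $it_{k+1}2^{j_0}$ on $K_k^1$ and $0$ on $K_k^2$. Let $p_k$ be $R_k$ times the first approximant plus the second. With $\varepsilon_k=\kappa2^{-k}$ and $m_k$ large, we obtain
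$$
\begin{aligned}
|p_k(z)-i(H_{n_k+1}-2H_{n_k})|&\le\varepsilon_k &&\text{on }R_kK_k^1,\\
|p_k(z)-(R_ku-2z)|&\le\varepsilon_k &&\text{on }R_kK_k^2,\\
|p_k(z)|&\le\varepsilon_k\max(1,e^x) &&\text{if }z\notin R_k\Pi_k(4)\text{ or }x\ge R_k,\\
|p_k(z)|&\le\varepsilon_ke^{|z|} &&\text{on }\mathbb C.
\end{aligned}\tag{14}
$$
We also take $m_k$ large enough that
$$\delta_kR_k\ge100(W+2^{j_0}),\qquad R_k\ge2r+C_2/\kappa,\qquad 10x\le\kappa e^x\ \text{ for }x\ge R_k.\tag{15}$$

Define
$$f=f_0+\sum_{k\ge1}p_k.$$
The series converges locally uniformly, and its sum is $O(e^{|z|})$. So $f$ is entire of order $\rho$.

On $\Sigma$ we have $x<0$ and $Y<0$. Hence $f(\Sigma)\subset\{|z-b|\le2\}\subset\Sigma$, and no point of $\Sigma$ escapes.

### 3.4. Boxes

A *box at time $n$ with parameters $(a,w)$* is a bent half-strip
$$\{z:x\ge-a,\ y^-\le Y(z)\le y^+\},\qquad\text{where }|y^\pm-(H_n\pm w)|\le\pi.$$
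We are free to prescribe $y^\pm$ modulo $2\pi$. Define the following boxes, where $n$ is the time of $(k,j)$.

| Box | Time | $a$ | $w$ | $y^\pm \bmod 2\pi$ |
|---|---|---|---|---|
| $T_n$ | every $n$ | $(2+3\delta_k)\ell_n+W$ | $3\delta_k2^j+W$ | $\pm\pi/2$ |
| $E_k$ | $n=n_k$ | $(2+\frac52\delta_k)\ell_n$ | $\frac52\delta_kR_k$ | $\arg u$ |
| $U_n$ | $n=n_k$ | $(2+\frac12\delta_k)\ell_n$ | $\frac12\delta_kR_k$ | $\pm\pi/2$ |

At all other times put $U_n=T_n$. Then
$$U_{n_k}\subset R_k\Pi_k(1)\subset E_k\subset T_{n_k},\qquad \partial E_k\subset R_k\bigl(\Pi_k(3)\setminus\operatorname{int}\Pi_k(2)\bigr).$$
On $T_n$ we have $0\le Y\le2H_n$ and $x\ge-3\ell_n$.

If $T_n$ meets $R_l\Pi_l(4)$, then $I(k,j)$ meets $I(l,m_l)$, because $W+\pi\le\delta_lR_l$. This forces $n=n_l$. Lemma 5 and (14) therefore give
$$|f(z)-\alpha_n(z)-e^z|\le C_1+3\kappa e^x\qquad(z\in U_n),\tag{16}$$
$$|f(z)-R_ku-e^z|\le C_1+3\kappa e^x\qquad(z\in\partial E_k).\tag{17}$$
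Here, when $n=n_k$ and $x\ge R_k$, we have used (15) to bound $|\alpha_n(z)-2z|$ and $|R_ku-2z|$ by $\kappa e^x$. In particular,
$$|f-\alpha_n|\le C_2\quad\text{on }U_n\cap\{x\le0\}.\tag{18}$$

**Lemma 7.** *We have $\partial E_k\cap I(f)=\emptyset$ for all $k$, and $f(\partial U_n)\cap T_{n+1}=\emptyset$ for all $n$.*

*Proof.* Let $z\in\partial E_k$. If $x\le0$, then $|f(z)-R_ku|\le C_2\le\kappa R_k$. If $x>0$, then $e^z=e^xu$, so (17) gives
$$|f(z)-(R_k+e^x)u|\le3\kappa(R_k+e^x).$$
In both cases $f(z)\in\Sigma$, so $z$ does not escape.

Let $(a,w)$ and $(a',w')$ be the parameters of $U_n$ and $T_{n+1}$. Then
$$2a-a'\ge W,\qquad 2w-w'\ge W.$$
These are equalities within a stage. At time $n_k$ they follow from (15) and $\delta_{k+1}=\delta_k/10$.

On the left side of $U_n$, (18) gives $\operatorname{Re}f\le-2a+C_2<-a'$.

On the top side we have $Y(f(z))\ge Y(\alpha_n(z))-(1+s)C_2$. For $x\le0$ this follows from (18). For $x>0$ it follows from (16), since there $e^z=ie^x$ and $3\kappa(1+s)<1$. Hence
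$$Y(f(z))-H_{n+1}\ge2(w-\pi)-(1+s)C_2>w'+\pi,$$
so $f(z)$ lies above $T_{n+1}$. On the bottom side $e^z=-ie^x$ for $x>0$, and the same argument puts $f(z)$ below $T_{n+1}$. ∎

### 3.5. A bounded component

Let $w_n$ be the point with real part $-\ell_n$ and height $H_n$. Then $\alpha_n(w_n)=w_{n+1}$. The closed disc $D_n$ of radius $C_2+1$ about $w_n$ lies in $U_n\cap\{x<0\}$. By (18) and Rouché's theorem, $f(D_n)\supset D_{n+1}$. By compactness, there is $z_*$ with $f^n(z_*)\in D_n$ for all $n$. In particular, $z_*\in I(f)$.

Let $\mathcal X$ be the component of $I(f)$ containing $z_*$. The connected set $f^{n_k}(\mathcal X)$ meets $E_k$ and, by Lemma 7, avoids $\partial E_k$. It therefore lies in $E_k\subset T_{n_k}$.

If $f^{n+1}(\mathcal X)\subset T_{n+1}$, then $f^n(\mathcal X)$ avoids $\partial U_n$, again by Lemma 7. It meets $U_n$, so it lies in $U_n\subset T_n$. Backward induction from the times $n_k$ now gives
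$$f^n(\mathcal X)\subset U_n\qquad\text{for all }n.$$

For $z\in\mathcal X$ write $z_n=f^n(z)$ and $x_n=\operatorname{Re}z_n$. We claim that
$$x_n>H_n\ \text{ and }\ x_{n+1}\ge-10x_n\quad\Longrightarrow\quad x_{n+1}>3x_n.\tag{19}$$
Otherwise $|x_{n+1}|\le10x_n$. The bounds on the heights then give $|z_{n+1}|\le(14+10s)x_n$ and $|\alpha_n(z_n)|\le8x_n$. By (16),
$$\tfrac12e^{x_n}\le C_1+(22+10s)x_n,$$
which contradicts (13).

Consider the relatively open subsets
$$\mathcal X_-=\{z\in\mathcal X:x_n<-2C_2\text{ for some }n\},\qquad \mathcal X_+=\{z\in\mathcal X:x_n>\ell_n\text{ for some }n\}.$$
Once the first inequality holds, it persists, by (18). Once the second holds, it persists by (19), since $x_{n+1}\ge-3\ell_{n+1}=-6\ell_n$. So the two sets are disjoint.

Suppose that $z\in\mathcal X$ belongs to neither. Then $-2C_2\le x_n\le\ell_n$ for all $n$. If $x_n>H_n$ for some $n$, repeated use of (19) gives $x_{n+i}>3^ix_n$ for all $i\ge1$. This contradicts $x_{n+i}\le2^i\ell_n$. Thus
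$$-2C_2\le x_n\le H_n,\qquad 0\le Y(z_n)\le2H_n\qquad\text{for all }n.$$
But $H_{n_k+1}\le2^{j_0+1}$ for every $k$. So the subsequence $(z_{n_k+1})$ is bounded, contrary to $z\in I(f)$.

Hence $\mathcal X$ is the disjoint union of $\mathcal X_-$ and $\mathcal X_+$. Since $\mathcal X$ is connected and $z_*\in\mathcal X_-$, the set $\mathcal X_+$ is empty. Therefore
$$\mathcal X\subset T_0\cap\{x\le\ell_0\},$$
which is bounded. This proves Theorem B. ∎

The construction requires $\rho>1$. It leaves open whether a counterexample of order at most one exists.
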